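\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\renewcommand{\proof}{\par\noindent\textit{Proof.}\ }

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ff}{\mathbf{F}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\ex}{\mathbf{e}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}

\title{Commuting subalgebras without commuting subgroups in the von Neumann algebras of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

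\begin{document}
\maketitle

\begin{abstract}
\noindent We construct a linear group in which every non-trivial element has abelian centralizer, but whose von Neumann algebra is not solid. Thus amenability of centralizers does not imply the Akemann-Ostrand property for linear groups. The group lies in $\GL(5,\ff_2(t))$, and the subalgebra with non-amenable commutant is generated by Arf invariants. We also give a finitely presented subgroup of $\SL(9,\zz)$ with abelian centralizers and a non-solid twisted group factor. For every $n\geq 4$ we find a diffuse subalgebra of $L(\SL(n,\zz))$ which has non-amenable commutant and intertwines into no subgroup with non-amenable centralizer. Finally, for $m\geq 3$ we construct an embedding of $L(\SL(m,\zz))$ in $L(\SL(2m,\zz))$ no part of which comes from a virtual homomorphism. Hence the analogue of Margulis superrigidity fails for embeddings between factors of higher rank lattices.
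\end{abstract}
\tableofcontents

\section{Introduction}
A countable group $\Gamma$ has the Akemann-Ostrand property if the representation of $\Gamma\times\Gamma$ on $l^2(\Gamma)$ is tempered modulo compact operators (\cite{AkOs}). For exact groups this forces $L(\Gamma)$ to be solid (\cite{Oz1}), and solidity in turn forces every infinite subgroup to have amenable centralizer. It is natural to ask whether, for linear groups, centralizers are the only obstruction. The familiar examples point in this direction. They include discrete subgroups of rank one simple Lie groups (\cite{Sk}), the groups $\zz^n\rtimes\SL(2,\zz)$ studied in \cite{Oz2} and \cite{Jo}, and Coxeter groups, whose algebras are solid unless the group contains the product of $\zz$ and a non-abelian free group (\cite{BGO}). In higher rank, Bassi and R{\u a}dulescu proved a mixing property for the Calkin representation of $\SL(3,\zz)$ which is strong enough to control centralizers (\cite{BaRa}; see also \cite{AmBa}). We show that the answer is negative. We also show that in $L(\SL(n,\zz))$, $n\geq4$, centralizers do not account for all subalgebras with large commutant, and that homomorphisms do not account for all embeddings of other lattice factors. The last fact contrasts with the theorem announced in \cite{OA}, by which finite index bimodules over these factors always come from isomorphisms between finite index subgroups.

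The mechanism is easiest to see in $\SL(4,\zz)$. This group contains $M_2(\zz)\rtimes(\SL(2,\zz)\times\SL(2,\zz))$, whose algebra is a crossed product over the torus $M_2(\rr)/M_2(\zz)$. Identify the torus with a fundamental domain in $M_2(\rr)$, and keep only those moves $x\mapsto gxh^{-1}$ which stay in the domain. They generate a non-amenable subalgebra, and they preserve $\det x$. The functions of the determinant thus form a diffuse algebra with large commutant, although they come from no subgroup. Here the ambient group still has large centralizers, since the differential of the determinant at a rational point is a rational vector with large stabilizer. To remove these we need invariants which have no differential. In characteristic two the Arf invariants modulo the primes of $\ff_2[t]$ play this role. The passage between actions on $\rr^n$ and on $\rr^n/\zz^n$ was used by Popa and Vaes in their work on cocycle superrigidity (\cite{PoVa}), and the link between solidity and the ergodic decomposition of subrelations is due to Chifan and Ioana (\cite{ChIo}).

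Section \ref{s2} collects general facts on crossed products and intertwining. Section \ref{s3} contains the example in characteristic two, and Section \ref{s4} the twisted example in characteristic zero. Section \ref{s5} deals with $\SL(n,\zz)$. The results are stated in Section \ref{s6}.

The group of Section \ref{s3} is not finitely generated, and the example of Section \ref{s4} requires a cocycle. We do not decide whether there is an untwisted linear example which is finitely generated or of characteristic zero. We make no claim about the Akemann-Ostrand property for $\SL(3,\zz)$ itself.

\section{Preliminaries}
\label{s2}
Throughout, $\ff_q$ is the field with $q$ elements and $\ex(s)=e^{2\pi i s}$. The canonical unitaries and trace of a group algebra or crossed product are denoted by $u_g$ and $\tau$. Null sets are neglected.

\subsection{Solidity and amenable actions}
A finite von Neumann algebra is \textit{solid} if every diffuse subalgebra has amenable relative commutant. By \cite{Oz1}, if $\Gamma$ is exact and has the Akemann-Ostrand property, then $L(\Gamma)$ is solid. We use two standard facts about amenability of non-singular actions.
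\begin{itemize}
\item[(A1)] An action of a countable group $\Lambda$ on a standard measure space $Y$ is amenable if and only if $L^\infty(Y)\rtimes\Lambda$ is amenable (\cite{An}).
\item[(A2)] If $\Lambda$ is a lattice in a locally compact second countable group $G$ and $H\subset G$ is a closed subgroup, the action of $\Lambda$ on $G/H$ is amenable if and only if $H$ is amenable (\cite{Zi}, Section 4.3).
\end{itemize}

\begin{lem}
\label{permanence}
Suppose that the action of $\Lambda$ on $Y$ is not amenable.
\begin{itemize}
\item[(i)] Some finitely generated subgroup of $\Lambda$ acts non-amenably.
\item[(ii)] Every finite index subgroup of $\Lambda$ acts non-amenably.
\item[(iii)] If $Y$ is a countable union of sets $Z_i$, one of the corners $1_{Z_i}(L^\infty(Y)\rtimes\Lambda)1_{Z_i}$ is not amenable.
\end{itemize}
\end{lem}
\proof We use (A1). An increasing union of amenable algebras generates an amenable algebra, which gives (i). If $\Lambda'$ has index $d$, then $L^\infty(Y)\rtimes\Lambda$ is the range of a conditional expectation on $L^\infty(Y\times\Lambda/\Lambda')\rtimes\Lambda\simeq(L^\infty(Y)\rtimes\Lambda')\otimes M_d(\mathbb{C})$, which gives (ii). Amenability passes from the corner of a projection to the corner of its central support, which gives (iii). $\Box$

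\subsection{Unfolding an action}
If $\Lambda$ acts on a countable abelian group $V$, then $L(V\rtimes\Lambda)=L^\infty(\widehat V)\rtimes\Lambda$. The next lemma places actions on larger spaces inside such an algebra (cf. \cite{PoVa}).

\begin{lem}
\label{unfold}
Let $\Lambda$ act by measure preserving transformations on a $\sigma$-finite space $Y$ and on a probability space $X$. Let $\pi:Y\to X$ be equivariant, and let $Z\subset Y$ be such that $\pi|_Z:Z\to X$ is a measure preserving isomorphism. For a function $f$ supported in $Z$ put $f^\flat=f\circ(\pi|_Z)^{-1}$. There is a unital trace preserving embedding
\begin{equation*}
1_Z(L^\infty(Y)\rtimes\Lambda)1_Z\longrightarrow L^\infty(X)\rtimes\Lambda
\end{equation*}
which sends $u_gf$ to $u_gf^\flat$ whenever $f$ is bounded and supported in $Z\cap g^{-1}Z$.
\end{lem}
\proof The elements $u_gf$ of the statement span a weakly dense $*$-subalgebra of the corner, and $(u_gf)(u_hf')=u_{gh}(f\circ h)f'$. If $f'(y)\neq0$, then $hy\in Z$, so that $f(hy)=f^\flat(h\pi(y))$. Hence $((f\circ h)f')^\flat=(f^\flat\circ h)(f')^\flat$ and the map is multiplicative. It preserves adjoints, because $(f\circ g^{-1})^\flat$ and $f^\flat\circ g^{-1}$ agree on $g\pi(Z\cap g^{-1}Z)$ and vanish elsewhere. It preserves the unit and the trace, so it extends to the weak closure. $\Box$

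\subsection{Fourier coefficients and subgroups}
For $x\in L(\Gamma)$ and $C\subset\Gamma$ put
\begin{equation*}
\|x\|_C^2=\sum_{\gamma\in C}|\tau(u_\gamma^*x)|^2.
\end{equation*}
Let $B\subset L(\Gamma)$ be a von Neumann subalgebra and $\Sigma\subset\Gamma$ a subgroup. We write $B\prec L(\Sigma)$ if a corner of $B$ embeds into $L(\Sigma)$ inside $L(\Gamma)$ in the sense of Popa. Suppose that $B$ is generated by a group of unitaries $\mathcal G$. By \cite{Po}, Theorem 2.1 and Corollary 2.3, we have $B\not\prec L(\Sigma)$ if and only if
\begin{equation}
\label{popa}
\inf_{y\in\mathcal G}\|y\|_{F\Sigma F}=0\qquad\mbox{ for every finite }F\subset\Gamma.
\end{equation}
It will be convenient to treat one subgroup at a time, and only left cosets.

\begin{defn}
Let $P$ be a countable group and $\mathcal G$ a group of unitaries in $L(P)$. We say that $\mathcal G$ \textit{avoids} a subgroup $\Sigma\subset P$ if $\inf_{y\in\mathcal G}\|y\|_{F\Sigma}=0$ for every finite $F\subset P$.
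\end{defn}

Recall that, in a unitary representation, the projection of a vector onto the invariant vectors belongs to the closed convex hull of its orbit.

\begin{lem}
\label{avoid}
Let $P$ and $\Sigma$ be subgroups of a countable group $\Gamma$, and let $\mathcal G$ be a group of unitaries in $L(P)$. If $\mathcal G$ avoids $P\cap\gamma\Sigma\gamma^{-1}$ for every $\gamma\in\Gamma$, then $\mathcal G''\not\prec L(\Sigma)$ inside $L(\Gamma)$.
\end{lem}
\proof Let $F\subset\Gamma$ be finite. The set $P\cap F\Sigma F$ is a finite union of cosets $\gamma_i\Sigma_i$, where $\gamma_i\in P$ and each $\Sigma_i$ is avoided. Let $e_i$ be the Jones projection of $L(\Sigma_i)\subset L(P)$. The group $\mathcal G$ acts by conjugation on $\mathcal H_i=L^2(\langle L(P),e_i\rangle,\Tr)$, and
\begin{equation}
\label{coefficient}
\langle ye_iy^*,u_\gamma e_iu_\gamma^*\rangle=\|y\|^2_{\gamma\Sigma_i}.
\end{equation}
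Let $\xi_i$ be the projection of $e_i$ onto the invariant vectors. For a finite set $E\subset P$ let $p_E$ be the sum of the projections $u_\gamma e_iu_\gamma^*$ over the cosets $\gamma\Sigma_i\subset E\Sigma_i$. For every $y\in\mathcal G$ we have
\begin{equation*}
\|\xi_i\|^2=\langle ye_iy^*,\xi_i\rangle\leq\|y\|_{E\Sigma_i}\|\xi_i\|+\|(1-p_E)\xi_i\|.
\end{equation*}
Take the infimum over $y$ and let $E$ increase to $P$. Since $p_E$ increases to $1$, we obtain $\xi_i=0$. Thus $0$ lies in the closed convex hull of the orbit of $(e_i)_i$ in $\bigoplus_i\mathcal H_i$. Pairing with $(u_{\gamma_i}e_iu_{\gamma_i}^*)_i$ and using (\ref{coefficient}), we get $\inf_y\sum_i\|y\|^2_{\gamma_i\Sigma_i}=0$. This proves (\ref{popa}). $\Box$

\section{An affine space in characteristic two}
\label{s3}
In this section we construct a non-amenable affine action whose linear part has no non-zero fixed vectors, and whose profinite completion has a diffuse algebra of invariant functions. We write
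\begin{equation*}
\oo=\ff_2[t],\qquad K=\ff_2(t),\qquad k=\ff_2((t^{-1})),\qquad\widehat\oo=\prod_{\mathfrak p}\oo_{\mathfrak p},
\end{equation*}
where $\oo_{\mathfrak p}$ runs over the completions of $\oo$ at its maximal ideals.

\subsection{Bivectors and Arf invariants}
Let $R$ be a commutative $\ff_2$-algebra. Let $e_1,f_1,e_2,f_2$ be the standard symplectic basis of $R^4$, and regard the symplectic form $\omega$ as a linear form on $\bigwedge^2R^4$. The group $\Sp(4,R)$ preserves $\omega$ and the bivector $\sigma=e_1\wedge f_1+e_2\wedge f_2$. Since $\omega(\sigma)=2=0$, we can define
\begin{equation*}
W(R)=\{\beta\;|\;\omega(\beta)=0\}/R\sigma,\qquad A(R)=\{\beta\;|\;\omega(\beta)=1\}/R\sigma.
\end{equation*}
Then $W(R)$ is free of rank $4$, and $A(R)$ is an affine space over it on which $\Sp(4,R)$ acts affinely. Put $\beta_0=e_1\wedge f_1$. Each point of $A(R)$ has a unique representative
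\begin{equation}
\label{coordinates}
\beta_0+a\,e_1\wedge e_2+b\,e_1\wedge f_2+c\,f_1\wedge e_2+d\,f_1\wedge f_2.
\end{equation}
We equip $A(k)\simeq k^4$ and $A(\widehat\oo)\simeq\widehat\oo^4$ with Haar measure. The functions in the next proof are a form of the classical invariant of \cite{Ar}.

\begin{lem}
\label{arf}
The algebra $L^\infty(A(\widehat\oo))$ has a diffuse subalgebra $\mathcal A$ which is fixed pointwise by $\Sp(4,\oo)$.
\end{lem}
\proof The Pfaffian is an $\Sp(4,R)$-invariant quadratic form on $\bigwedge^2R^4$. Its value on (\ref{coordinates}) is $ad+bc$, and
\begin{equation*}
\Pf(\beta+s\sigma)=\Pf(\beta)+s\,\omega(\beta)+s^2.
\end{equation*}
The trace from a finite field $\ff_q$ to $\ff_2$ vanishes on every $s+s^2$. Hence
\begin{equation*}
\beta\mapsto(-1)^{\Tr_{\ff_q/\ff_2}\Pf(\beta)}
\end{equation*}
is a well-defined $\Sp(4,\ff_q)$-invariant function on $A(\ff_q)$. The mean of $(-1)^{\Tr(ad)}$ over $(a,d)\in\ff_q^2$ is $1/q$, so this function has mean $1/q^2$. Composing with reduction modulo $\mathfrak p$, we get an $\Sp(4,\oo)$-invariant function $\varepsilon_{\mathfrak p}$ on $A(\widehat\oo)$ for each $\mathfrak p$. These infinitely many functions are independent, and each takes either of its values with probability at most $5/8$. They therefore generate a diffuse algebra. $\Box$

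\subsection{A group of rank one}
On $K^5$, with basis $e_1,f_1,e_2,f_2,r$, consider the quadratic form
\begin{equation*}
Q(x_1,y_1,x_2,y_2,z)=x_1y_1+\big(tx_2^2+x_2y_2+t^{-1}y_2^2+z^2\big).
\end{equation*}
Its polar form is $\omega$, with radical $Kr$, and $Q(r)=1$. Thus $\SO(Q)$ is an adjoint simple algebraic $K$-group of type $B_2$, whose points over a field are all the isometries of $Q$ (\cite{KMRT}, Chapter VI). An isometry fixes $r$ and acts symplectically on the quotient by $r$. Put
\begin{equation*}
G=\SO(Q)(k),\qquad\Lambda_0=\SO(Q)(K)\cap\GL(5,\oo).
\end{equation*}
We obtain homomorphisms $G\to\Sp(4,k)$ and $\Lambda_0\to\Sp(4,\oo)$. By the theorem of Behr and Harder, $\Lambda_0$ is a lattice in $G$ (\cite{Ma}, Section I.3.2).

\begin{lem}
\label{witt}
The form $Q$ does not vanish identically on any plane of $k^5$. In particular $G$ has $k$-rank one.
\end{lem}
\proof The ternary form in brackets is $t^{-1}N(tx_2,y_2)+z^2$, where $N(x,y)=x^2+xy+y^2$. Since $N$ has no non-trivial zero over $\ff_2$, we have $|N(x,y)|=\max(|x|,|y|)^2$. So the first summand has odd valuation unless $x_2=y_2=0$, while $z^2$ has even valuation unless $z=0$. The ternary form is therefore anisotropic over $k$, and the only zeros of $Q$ in $e_1^\perp$ are the multiples of $e_1$. A plane on which $Q$ vanishes meets $e_1^\perp$, hence contains $e_1$, hence lies in $e_1^\perp$. This is impossible. $\Box$

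\begin{lem}
\label{nofixed}
An element $g\in\Lambda_0$ of infinite order does not have the eigenvalue $1$ on $W(K)$.
\end{lem}
\proof Let $\alpha_1^{\pm1},\alpha_2^{\pm1}$ be the eigenvalues of $g$ on $K^4$, taken in an algebraic closure of $k$, with $|\alpha_1|\geq|\alpha_2|\geq1$. The eigenvalues on $W(K)$ are the four products $\alpha_1^{\pm1}\alpha_2^{\pm1}$, so it suffices to show that $|\alpha_1|>|\alpha_2|=1$.

The characteristic polynomial of $g$ factors over $k$ according to the absolute values of its roots. If $|\alpha_2|>1$, there is thus a plane in $k^5$ on which $g^{-n}\to0$. By invariance $Q$ vanishes on this plane, contradicting Lemma \ref{witt}. Hence $|\alpha_2|=1$. If also $|\alpha_1|=1$, the coefficients of the characteristic polynomial are elements of $\oo$ of absolute value at most $1$, so they lie in $\ff_2$. The eigenvalues are then roots of unity and a power of $g$ is unipotent. In characteristic two this forces $g$ to have finite order. $\Box$

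\medskip
The affine action behaves very differently from its linear part.

\begin{prop}
\label{nonamenable}
The action of $\Lambda_0$ on $A(k)$ is not amenable.
\end{prop}
\proof We first show that the $G$-orbit of $\beta_0$ is open. For $v\in ke_2+kf_2$ define a linear map $n_v$ by
\begin{equation*}
n_ve_1=e_1,\qquad n_vf_1=f_1+v+Q(v)e_1,\qquad n_vu=u+\omega(u,v)e_1,
\end{equation*}
where $u\in ke_2+kf_2+kr$. This map preserves $Q$ and $\omega$ on the basis, so $n_v\in G$. Define $\bar n_v\in G$ in the same way, with $e_1$ and $f_1$ interchanged. Then
\begin{equation*}
n_v\beta_0=\beta_0+e_1\wedge v,\qquad\bar n_v\beta_0=\beta_0+f_1\wedge v.
\end{equation*}
The polynomial map $(v,v')\mapsto\bar n_{v'}n_v\beta_0$ has differential $(v,v')\mapsto e_1\wedge v+f_1\wedge v'$ at the origin, and this is an isomorphism onto $W(k)$. By the inverse function theorem over $k$ the orbit is open. We identify it with $G/H$, where $H$ is the stabilizer of $\beta_0$; Haar measure on $A(k)$ gives the invariant measure class.

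The isometries of $ke_1+kf_1+kr$, extended by the identity on $ke_2+kf_2$, form a closed subgroup $\SO(x_1y_1+z^2)(k)\simeq\PGL(2,k)$ of $G$. Modulo $r$ they act symplectically on the plane spanned by $e_1$ and $f_1$, so they fix $\beta_0$. Thus $H$ is not amenable, and (A2) applies to the invariant open set $G/H$. $\Box$

\subsection{The semidirect product}
By Lemma \ref{witt}, $G$ acts properly on its Bruhat-Tits tree (\cite{Ti}). A finitely generated subgroup of $\Lambda_0$ acts on this tree with finite stabilizers, and is therefore virtually free (\cite{Se}, II.2.6). Proposition \ref{nonamenable} and Lemma \ref{permanence} now provide a finitely generated free subgroup $\Lambda\subset\Lambda_0$ whose action on $A(k)$ is not amenable. In particular $\Lambda$ is not abelian. Let $V\simeq K^4$ be the dual vector space of $W(K)$, with the contragredient action, and put
\begin{equation*}
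\Gamma_1=V\rtimes\Lambda\subset\GL(5,K).
\end{equation*}

\begin{lem}
\label{centralizers}
The group $\Lambda$ acts freely on $V\setminus\{0\}$. Every non-trivial element of $\Gamma_1$ has abelian centralizer.
\end{lem}
\proof The first assertion follows from Lemma \ref{nofixed}. It shows that the centralizer of a non-zero $v\in V$ is $V$. It also shows that, for $g\neq e$, the centralizer of $(v,g)$ meets $V$ trivially. That centralizer then embeds in the centralizer of $g$ in $\Lambda$, which is cyclic. $\Box$

\begin{prop}
\label{notsolid}
The algebra $L(\Gamma_1)$ is not solid.
\end{prop}
\proof Let $\mathbb A$ be the ring of adeles of $K$. The Pontryagin dual of $K$ is $\mathbb A/K=(k\times\widehat\oo)/\oo$ (\cite{We}, Chapter IV). Hence, with the natural linear action of $\Lambda$,
\begin{equation*}
X:=\widehat V=\big(W(k)\times W(\widehat\oo)\big)/W(\oo),
\end{equation*}
where $W(\oo)$ is embedded diagonally. Let $\Lambda$ act diagonally on $Y=A(k)\times A(\widehat\oo)$, and define
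\begin{equation*}
\pi:Y\to X,\qquad\pi(x,y)=(x-\beta_0,\,y-\beta_0)+W(\oo).
\end{equation*}
The action preserves Haar measure, since its linear part lies in $\GL(4,\oo)$. The map $\pi$ is equivariant, since $g\beta_0-\beta_0\in W(\oo)$ for every $g\in\Lambda$.

Write $k=\oo\oplus\mathfrak m$, with $\mathfrak m=t^{-1}\ff_2[[t^{-1}]]$ of measure $1$. Countably many translates of $\mathfrak m^4$ cover $A(k)$. By Lemma \ref{permanence} (iii) there is one of them, say $Z_0$, for which
\begin{equation*}
\mathcal B=1_{Z_0}\big(L^\infty(A(k))\rtimes\Lambda\big)1_{Z_0}
\end{equation*}
is not amenable. The set $Z=Z_0\times A(\widehat\oo)$ is a fundamental domain for the translation action of $W(\oo)$ on $Y$. So Lemma \ref{unfold} embeds $1_Z(L^\infty(Y)\rtimes\Lambda)1_Z$ unitally in $L(\Gamma_1)$. This corner contains $\mathcal B$, and its center contains the diffuse algebra $1_{Z_0}\otimes\mathcal A$ given by Lemma \ref{arf}. The relative commutant of that diffuse algebra is a finite von Neumann algebra containing $\mathcal B$, so it is not amenable. $\Box$

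\section{A twisted example in characteristic zero}
\label{s4}
We now give a finitely presented example, at the price of a scalar cocycle. A compact real place takes over the role of $\widehat\oo$.

Let $D$ be the quaternion algebra over $\mathbb Q(\sqrt2)$ with $i^2=-1$, $j^2=\sqrt2$, $ij=-ji$. Let $V\simeq\zz^8$ be the $\zz[\sqrt2]$-span of $1,i,j,ij$. The two real places give
\begin{equation*}
E:=V\otimes_\zz\rr=E_1\oplus E_2,\qquad E_1=M_2(\rr),\quad E_2=\mathbb H,
\end{equation*}
where $\mathbb H$ denotes Hamilton's quaternions. In particular $D$ is a division algebra. The elements of $V$ of reduced norm one form a cocompact lattice in $\SL(2,\rr)\subset E_1$. Let $\Lambda$ be a torsion free finite index subgroup of this lattice. It is a surface group, and it acts on $V$ by left multiplication. Put
\begin{equation*}
\Gamma_2=V\rtimes\Lambda\subset\SL(9,\zz).
\end{equation*}
This group is finitely presented. Since $D$ has no zero divisors, $\Lambda$ acts freely on $V\setminus\{0\}$. The proof of Lemma \ref{centralizers} shows that non-trivial elements of $\Gamma_2$ have abelian centralizers. In particular their conjugacy classes are infinite, and every twisted group algebra of $\Gamma_2$ is a factor.

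For $x\in E$ let $x^1,x^2\in\rr^2$ be the columns of its component in $E_1$. The alternating form $\Omega(x,y)=\det(x^1,y^1)-\det(x^2,y^2)$ is $\Lambda$-invariant and has radical $E_2$. It gives a continuous $2$-cocycle on $G=E\rtimes\Lambda$,
\begin{equation*}
c\big((x,g),(y,h)\big)=\ex\big(\Omega(x,gy)/2\big).
\end{equation*}

\begin{prop}
\label{twisted}
The twisted group factor $L_c(\Gamma_2)$ contains a unital copy of $L(\zz\times\Lambda)$.
\end{prop}
\proof We compare the algebra of the unimodular group $G$ with that of its lattice $\Gamma_2$, as in \cite{AtSc}. Let $\lambda$ be the left $c$-regular representation of $G$. Let $\mathcal F\subset E$ be a fundamental domain for $V$, normalized to have measure $1$, so that $G=\mathcal F\Gamma_2$. Identify $L^2(G)$ with $L^2(\mathcal F)\otimes l^2(\Gamma_2)$ by sending $\xi$ to the function $(x,\gamma)\mapsto\overline{c(x,\gamma)}\xi(x\gamma)$. The twisted right translations by $\Gamma_2$ then act on the second factor only. Since $\lambda(G)$ commutes with them,
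\begin{equation*}
\lambda(G)''\subset\mathcal M:=\mathbb B(L^2(\mathcal F))\,\overline\otimes\,L_c(\Gamma_2).
\end{equation*}
For $y\in\mathcal M$ the canonical trace $\Tr(y^*y)$ is the square of the Hilbert-Schmidt norm of the restriction of $y$ to $L^2(\mathcal F)\otimes\delta_e$. Hence, if $f,f'\in L^2(G)$ define bounded twisted convolution operators,
\begin{equation}
\label{plancherel}
\Tr\big(\lambda(f')^*\lambda(f)\big)=\langle f,f'\rangle.
\end{equation}

By the Stone-von Neumann theorem, $\mathcal N=\lambda(E_1)''$ is isomorphic to $\mathbb B(L^2(\rr)\otimes\overline{L^2(\rr)})$, and its rank one operators are twisted convolutions by functions in $L^2(E_1)$ (\cite{Fo}, Chapter 1). Let $\mu$ be the projective metaplectic representation of $\SL(2,\rr)$ on $L^2(\rr)$. The unitaries $W_g=\mu(g)\otimes\overline{\mu(g)}\in\mathcal N$ form a genuine representation of $\Lambda$, and $W_g\lambda(x)W_g^*=\lambda(gx)$ for $x\in E_1$. Therefore the unitaries
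\begin{equation*}
U_g=W_g^*\lambda(g),\qquad g\in\Lambda,
\end{equation*}
commute with $\mathcal N$ and form a representation of $\Lambda$. The algebra $\lambda(E_2)''=L^\infty(\widehat{E_2})$ also commutes with $\mathcal N$. Since $\Lambda$ acts on $E_2$ by unit quaternions, the $U_g$ commute with all radial functions on $\widehat{E_2}\simeq\rr^4$.

Let $p_1\in\mathcal N$ be a minimal projection, let $p_2\in L^\infty(\widehat{E_2})$ be the indicator of the ball of radius $R$ about $0$, and put $p=p_1p_2$. By (\ref{plancherel}), $\Tr(p)$ is a positive constant times $R^4$. Choose $R$ so that $\Tr(p)=1$; then $p\mathcal Mp\simeq L_c(\Gamma_2)$. Let $z$ be the product of $p$ and the radial function $\xi\mapsto\ex(|\xi|^4/R^4)$. The unitaries $z^nU_gp$ form a representation of $\zz\times\Lambda$ in $p\mathcal Mp$. Each is the twisted convolution by an $L^2$-function on the coset $E\times\{g\}$. By (\ref{plancherel}) its trace is zero if $g\neq e$, and is $\int_0^1\ex(ns)\,ds$ if $g=e$. The representation thus has the regular trace, and it generates $L(\zz\times\Lambda)$. $\Box$

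\section{Subalgebras of $L(\SL(n,\zz))$}
\label{s5}
In this section we apply Lemma \ref{unfold} to the tori dual to unipotent radicals in $\SL(n,\zz)$. We then determine the subgroups into which the resulting algebras intertwine.

\subsection{Polynomial phases}
Let $\pi:\rr^N\to X=\rr^N/\zz^N$ be the quotient map. Let $V$ be the dual lattice, so that $v\in V$ is the character $\ex(\langle v,\cdot\rangle)$. Fix a Borel fundamental domain $Z\subset\rr^N$ for $\zz^N$.

If $V_0\subset V$ has infinite index, there is a non-zero $b\in\zz^N$ with $\langle V_0,b\rangle=0$. For every coset $C=v+V_0$ and $f\in L^\infty(X)$ we then have
\begin{equation}
\label{circle}
\|f\|_C^2\leq\int_X\Big|\int_0^1f(x+sb)\,\ex(-s\langle v,b\rangle)\,ds\Big|^2dx.
\end{equation}
Indeed, the inner integral is the orthogonal projection of $f$ onto the span of the characters $v'$ with $\langle v',b\rangle=\langle v,b\rangle$. If $f\geq0$ we may drop the exponential. Since averaging along $b$ is an orthogonal projection, we get
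\begin{equation}
\label{circle2}
\|f\|_C^2\leq\int_X\int_0^1f(x)f(x+sb)\,ds\,dx.
\end{equation}

\begin{lem}
\label{phase}
Let $p$ be a real polynomial on $\rr^N$ whose derivative along each non-zero $b\in\zz^N$ is not identically zero. Let $z=(\ex(p)1_Z)^\flat\in L(V)$. Then $\{z\}''$ is diffuse. If $V$ and $\Sigma$ are subgroups of a countable group $\Gamma$, then $\{z\}''\prec L(\Sigma)$ if and only if $\Sigma$ contains a finite index subgroup of a conjugate of $V$.
\end{lem}
\proof We claim that $\|z^n\|_C\to0$ for every coset $C$ of an infinite index subgroup of $V$. Choose $b$ as above. For almost every $x$, all the polynomials $s\mapsto p(x+sb-d)$, $d\in\zz^N$, are non-constant. The sets $I_d=\{s\in[0,1]\;|\;x+sb-d\in Z\}$ partition $[0,1]$, and for $f=z^n$ the inner integral in (\ref{circle}) is
\begin{equation*}
\sum_d\int_{I_d}\ex\big(np(x+sb-d)\big)\,\ex(-s\langle v,b\rangle)\,ds.
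\end{equation*}
A non-constant polynomial pushes absolutely continuous measures forward to absolutely continuous measures. Each term therefore tends to $0$ by the Riemann-Lebesgue lemma, and the claim follows by dominated convergence.

Taking $C$ to be a point, we see that $z^n\to0$ weakly, so $\{z\}''$ is diffuse. Suppose that every conjugate of $\Sigma$ meets $V$ in a subgroup of infinite index. For finite $F\subset\Gamma$ the set $V\cap F\Sigma F$ is then a finite union of cosets as in the claim, and (\ref{popa}) holds. The converse is clear, since $z\in L(V)$. $\Box$

\subsection{An embedding of $L(\SL(m,\zz))$}
\label{embedding}
Let $m\geq2$, $H=\SL(m,\rr)$ and $\Lambda=\SL(m,\zz)$. Let $\Lambda\times\Lambda$ act on $M_m(\rr)$ and on $X=M_m(\rr)/M_m(\zz)$ by $(g,h)x=gxh^{-1}$. We identify the dual lattice $V$ with $M_m(\zz)$ through $\langle v,x\rangle=\Tr(vx)$. Then $L^\infty(X)\rtimes(\Lambda\times\Lambda)=L(P)$, where
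\begin{equation*}
P=V\rtimes(\Lambda\times\Lambda)=\left\{\left(\begin{array}{cc}h&v\\0&g\end{array}\right)\;\Big|\;g,h\in\Lambda,\ v\in M_m(\zz)\right\}\subset\SL(2m,\zz).
\end{equation*}
Consider the invariant set $Y=\{x\in M_m(\rr)\;|\;1\leq\det x\leq R\}$. In the coordinates $x=r^{1/m}y$, $y\in H$, Lebesgue measure $\nu$ is a multiple of $r^{m-1}dr\,dy$. Since $\Lambda$ is a lattice in $H$, we can choose $R$ so that $Y/\Lambda$ has measure $1$.

\begin{lem}
\label{domain}
There is a Borel set $Z\subset Y$ which is a fundamental domain both for right multiplication by $\Lambda$ on $Y$ and for translation by $M_m(\zz)$ on $M_m(\rr)$.
\end{lem}
\proof Choose $Z\subset Y$ maximal, up to null sets, such that $\pi|_Z$ is injective and the sets $Zh$, $h\in\Lambda$, are pairwise disjoint. It suffices to show that $\nu(Z)=1$. Otherwise $Y'=Y\setminus Z\Lambda$ and $X'=X\setminus\pi(Z)$ both have positive measure. Right multiplication by $\Lambda$ is ergodic on $X$, because its orbits in $V\setminus\{0\}$ are infinite. Hence the invariant set $\pi(Y')$ is conull, and $Y'\cap\pi^{-1}(X')$ has positive measure. Take a subset of it of positive measure which lies in one unit cube and in one fundamental domain for $\Lambda$. Adding this subset to $Z$ contradicts maximality. $\Box$

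\medskip
For $g\in\Lambda$ and $x\in Z$ let $h(g,x)$ be the element of $\Lambda$ such that
\begin{equation*}
T_gx:=g\,x\,h(g,x)^{-1}\in Z.
\end{equation*}
Then $T$ is the measure preserving action of $\Lambda$ on $Y/\Lambda\simeq Z$, and $h(g'g,x)=h(g',T_gx)h(g,x)$. This is the usual cocycle of a measure equivalence coupling (see \cite{Fu}). Put $Z_{g,h}=\{x\in Z\;|\;h(g,x)=h\}$ and $p(x)=((\det x)^m-1)/(R^m-1)$. We define elements of $L(P)$ by
\begin{equation*}
w_g=\sum_{h\in\Lambda}u_{(g,h)}1_{Z_{g,h}}^\flat,\qquad z=(\ex(p)1_Z)^\flat.
\end{equation*}

\begin{lem}
\label{theta}
The map $(n,g)\mapsto z^nw_g$ extends to a unital trace preserving embedding $\theta:L(\zz\times\Lambda)\to L(P)$.
\end{lem}
\proof By Lemma \ref{unfold} we may compute in $1_Z(L^\infty(Y)\rtimes(\Lambda\times\Lambda))1_Z$. For fixed $g$, the sets $Z_{g,h}$ partition $Z$, and so do their images under $T_g$. Hence $w_g$ is unitary. The cocycle identity gives $w_{g'}w_g=w_{g'g}$. Since $p$ is invariant under $\Lambda\times\Lambda$, the unitary $z$ commutes with every $w_g$. If $g\neq e$, then $\tau(z^nw_g)=0$. Finally $p$ is uniformly distributed on $[0,1]$ with respect to $\nu|_Z$, so $\tau(z^n)=0$ for $n\neq0$. $\Box$

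\begin{prop}
\label{dense}
The group $\{w_g\}_{g\in\Lambda}$ avoids every subgroup $\Sigma$ of infinite index in $P$.
\end{prop}
\proof We distinguish two cases.

$(i)$: Suppose that $V_0=V\cap\Sigma$ has infinite index in $V$. Choose a non-zero $b\in M_m(\zz)$ with $\langle V_0,b\rangle=0$. For $x\in Z$ and $s\in[0,1]$ let $x_s$ be the point of $Z$ congruent to $x+sb$ modulo $M_m(\zz)$. For each $s$ the map $x\mapsto x_s$ preserves $\nu|_Z$. Given $\gamma\in P$ and $g,h\in\Lambda$, the set $\{v\in V\;|\;(g,h)v\in\gamma\Sigma\}$, where the product is taken in $P$, is empty or a coset of $V_0$. Summing (\ref{circle2}) over $h$, we obtain
\begin{equation}
\label{collision}
\|w_g\|^2_{\gamma\Sigma}\leq(\nu\times ds)\big\{(x,s)\in Z\times[0,1]\;|\;h(g,x)=h(g,x_s)\big\}.
\end{equation}
On the set appearing here we have
\begin{equation}
\label{bounded}
g\,x_sx^{-1}g^{-1}=(T_gx_s)(T_gx)^{-1}.
\end{equation}

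Choose $a\in\Lambda$ with real eigenvalues $\alpha>1>\alpha'>0$. Let $\ell$ be a row vector with $\ell a=\alpha\ell$ and $\eta$ a column vector with $a\eta=\alpha'\eta$, both non-zero. The vectors $\ell g$, $g\in\Lambda$, span $\rr^m$, so after conjugating $a$ we may assume that $\ell b\neq0$. Then $\ell bx^{-1}\eta\neq0$ for almost every $x$. For such $x$ and each $d\in M_m(\zz)$, the affine function $s\mapsto\ell(x+sb-d)x^{-1}\eta$ has only one zero. Hence $\ell x_sx^{-1}\eta\neq0$ for almost every $(x,s)$. Since
\begin{equation*}
\ell\,a^nx_sx^{-1}a^{-n}\eta=(\alpha/\alpha')^n\,\ell x_sx^{-1}\eta,
\end{equation*}
the left side of (\ref{bounded}) tends to infinity almost everywhere along $g=a^n$.

Given $\epsilon>0$, choose a bounded set $B\subset Z$ with $\nu(Z\setminus B)<\epsilon$. The set $BB^{-1}$ is bounded, because $\det\geq1$ on $Z$. For every $g$, the right side of (\ref{bounded}) lies in $BB^{-1}$ outside a set of measure $2\epsilon$. So the right side of (\ref{collision}), for $g=a^n$, has upper limit at most $2\epsilon$. Thus $\|w_{a^n}\|_{\gamma\Sigma}\to0$ for every $\gamma\in P$, and $\Sigma$ is avoided.

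$(ii)$: Suppose that $V\cap\Sigma$ has finite index in $V$. The image $S$ of $\Sigma$ in $\Lambda\times\Lambda$ then has infinite index. Put $\mathcal Q=(\Lambda\times\Lambda)/S$, and let $\rho$ be the Koopman representation of the action
\begin{equation*}
g\cdot(x,C)=\big(T_gx,\,(g,h(g,x))C\big)
\end{equation*}
of $\Lambda$ on $Z\times\mathcal Q$. If $C\in\mathcal Q$ is the image of $\gamma\Sigma$, then
\begin{equation*}
\|w_g\|^2_{\gamma\Sigma}\leq\nu\{x\in Z\;|\;(g,h(g,x))\in C\}=\langle\rho(g)1_{Z\times\{S\}},1_{Z\times\{C\}}\rangle.
\end{equation*}
It is enough to show that $\rho$ has no non-zero invariant vector. Indeed, $0$ then lies in the closed convex hull of the orbit of $1_{Z\times\{S\}}$, so every finite sum of these non-negative coefficients has infimum $0$.

Suppose that $\phi$ is a non-zero invariant vector. Let $\Lambda\times\Lambda$ act diagonally on $Y\times\mathcal Q$. Since $Z\times\mathcal Q$ is a fundamental domain for $\{e\}\times\Lambda$, the function $\phi$ extends to a $\Lambda\times\Lambda$-invariant function on $Y\times\mathcal Q$. Restrict it to a suitable level set of the determinant. We get a non-zero $\Lambda\times\Lambda$-invariant function on $H\times\mathcal Q$, still denoted by $\phi$, such that $\sum_C|\phi(x,C)|^2$ is finite almost everywhere. This sum is constant, because $\Lambda$ acts ergodically on $H/\Lambda$ by Moore's theorem (\cite{Zi}, Section 2.2). Define
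\begin{equation*}
\Phi(x_1,x_2,C)=\phi(x_1x_2^{-1},C),\qquad x_1,x_2\in H,\ C\in\mathcal Q.
\end{equation*}
This function is invariant under the left diagonal action of $\Lambda\times\Lambda$. As $\Lambda\times\Lambda$ is a lattice in $H\times H$, it gives a non-zero square integrable function on
\begin{equation*}
(\Lambda\times\Lambda)\backslash(H\times H\times\mathcal Q)=S\backslash(H\times H).
\end{equation*}
It is fixed by right translation by $(y,y)$ for every $y\in H$. If $u\in H$ is an elementary unipotent matrix, there is a diagonal $y$ with $y^nuy^{-n}\to e$. By Mautner's lemma, $\Phi$ is fixed by $(u,e)$ and by $(e,u)$. These elements generate $H\times H$, so $\Phi$ is constant. Then $S$ has finite covolume, which contradicts the fact that it has infinite index in $\Lambda\times\Lambda$. $\Box$

\section{Statement of the results}
\label{s6}
We now collect the conclusions of the previous three sections.

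\begin{thm}
\label{main1}
There is a subgroup $\Gamma_1\subset\GL(5,\ff_2(t))$, the semidirect product of $\ff_2(t)^4$ by a finitely generated free group, such that:
\begin{itemize}
\item[-] the centralizer of every non-trivial element of $\Gamma_1$ is abelian;
\item[-] $L(\Gamma_1)$ is a ${\rm II}_1$ factor which is not solid;
\item[-] $\Gamma_1$ does not have the Akemann-Ostrand property.
\end{itemize}
There is also a finitely presented subgroup $\Gamma_2\subset\SL(9,\zz)$, in which the centralizer of every non-trivial element is abelian, with a twisted group factor $L_c(\Gamma_2)$ which is not solid.
\end{thm}
\proof The first assertion is Lemma \ref{centralizers}. Since $\Gamma_1$ is not amenable, it implies that all non-trivial conjugacy classes are infinite. Proposition \ref{notsolid} then gives the second assertion. The group $\Gamma_1$ is exact, being abelian-by-free, so the third follows from \cite{Oz1}. For $\Gamma_2$ we use Proposition \ref{twisted}, where $L(\zz)$ is diffuse and $L(\Lambda)$ is not amenable. $\Box$

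\begin{thm}
\label{main2}
Let $m\geq2$ and let $V\subset P$ be as in Subsection \ref{embedding}. Let $\Gamma$ be any countable group containing $P$, for instance $\SL(2m,\zz)$, or $\PSL(2m,\zz)$ if $m$ is odd. There is a unital trace preserving embedding
\begin{equation*}
\theta:L(\zz\times\SL(m,\zz))\to L(\Gamma)
\end{equation*}
such that, for every subgroup $\Sigma\subset\Gamma$:
\begin{itemize}
\item[-] $\theta(L(\zz))\prec L(\Sigma)$ if and only if $\Sigma$ contains a finite index subgroup of a conjugate of $V$;
\item[-] $\theta(L(\SL(m,\zz)))\prec L(\Sigma)$ if and only if $\Sigma$ contains a finite index subgroup of a conjugate of $P$.
\end{itemize}
\end{thm}
\proof Take $\theta$ from Lemma \ref{theta}. The derivative of $(\det x)^m$ along $b$ is $m(\det x)^m\Tr(x^{-1}b)$, which is not identically zero for $b\neq0$. So Lemma \ref{phase} gives the first equivalence. In the second, the condition is sufficient because $\theta$ takes values in $L(P)$. It is necessary by Proposition \ref{dense} and Lemma \ref{avoid}. $\Box$

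\begin{cor}
For every $n\geq4$ there is a diffuse abelian subalgebra $\mathcal A\subset L(\SL(n,\zz))$ with non-amenable relative commutant, such that $\mathcal A\not\prec L(\Sigma)$ for every subgroup $\Sigma$ whose centralizer is not abelian.
\end{cor}
\proof For $n=4$ take $\mathcal A=\theta(L(\zz))$, with $m=2$. For $n\geq5$ let $q=x_1^2+\dots+x_{n-2}^2-x_{n-1}^2$ and $\Lambda=\SO(q,\zz)$. Let $V$ be the lattice dual to $\zz^{n-1}$, and embed $V\rtimes\Lambda$ in $\SL(n,\zz)$ as a group of affine maps. The set $\{q>0\}$ is the product of a half-line and $\SO(n-2,1)/\SO(n-3,1)$. By (A2) the action of $\Lambda$ on $\rr^{n-1}$ is not amenable. By Lemma \ref{permanence} (iii) there is a unit cube $Z$ for which $1_Z(L^\infty(\rr^{n-1})\rtimes\Lambda)1_Z$ is not amenable. Lemma \ref{unfold} embeds this corner in $L(V\rtimes\Lambda)$, where it commutes with $z=(\ex(q)1_Z)^\flat$. Put $\mathcal A=\{z\}''$.

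In both cases Lemma \ref{phase} shows that $\mathcal A$ is diffuse, and that $\mathcal A\prec L(\Sigma)$ only if $\Sigma$ contains a finite index subgroup of a conjugate of $V$. Here $V$ consists of all integral upper unipotent matrices for a decomposition into two blocks. A block computation shows that the centralizer of any finite index subgroup of $V$ lies in the abelian group $\pm V$. $\Box$

\begin{cor}
Let $m\geq3$, and let $\Gamma$ and $\theta$ be as in Theorem \ref{main2}. Let $\Lambda'\subset\SL(m,\zz)$ be a finite index subgroup, $\delta:\Lambda'\to\Gamma$ a homomorphism and $\kappa:\Lambda'\to U(d)$ a representation. If $x\in L(\Gamma)\otimes M_{1,d}(\mathbb C)$ satisfies
\begin{equation*}
\theta(u_g)\,x=x\,(u_{\delta(g)}\otimes\kappa(g))\qquad\mbox{ for every }g\in\Lambda',
\end{equation*}
then $x=0$. In particular, there is a unital embedding of ${\rm II}_1$ factors $L(\SL(3,\zz))\to L(\PSL(6,\zz))$ no part of which comes from a virtual homomorphism.
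\end{cor}
\proof Suppose that $x\neq0$. Put $\Sigma=\delta(\Lambda')$, and let $\mathbb E$ be the trace preserving expectation onto $L(\Sigma)\otimes M_d(\mathbb C)$. For $g\in\Lambda'$ we have
\begin{equation*}
\|\mathbb E(x^*\theta(u_g)x)\|_2=\|\mathbb E(x^*x)\|_2>0.
\end{equation*}
If the $g_i$ are representatives of the left cosets of $\Lambda'$, then $\sum_i\|\mathbb E(x^*\theta(u_{g_i})^*\theta(u_g)x)\|_2$ is bounded away from $0$ on all of $\SL(m,\zz)$. By Popa's criterion, $\theta(L(\SL(m,\zz)))\prec L(\Sigma)$. Theorem \ref{main2} then shows that $\Sigma$ contains a copy of $\zz^{m^2}$.

In particular $\Sigma$ is infinite, so $\delta$ has finite kernel by Margulis' normal subgroup theorem (\cite{Ma}, Chapter IV). Thus $\delta$ is injective on a torsion free subgroup of finite index, and $\SL(m,\zz)$ contains a copy of $\zz^{m^2}$. This copy acts freely and properly on the contractible manifold $\SL(m,\rr)/\SO(m)$, whose dimension is less than $m^2$. This is impossible. $\Box$

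\begin{thebibliography}{99}
\bibitem{AkOs} C. A. Akemann and P. A. Ostrand, \textit{On a tensor product $C^*$-algebra associated with the free group on two generators}, J. Math. Soc. Japan 27 (1975), 589--599.
\bibitem{AmBa} T. Amrutam and J. Bassi, \textit{On relative commutants of subalgebras in group and tracial crossed product von Neumann algebras}, Pacific J. Math. 331 (2024), no. 1.
\bibitem{An} C. Anantharaman-Delaroche, \textit{Action moyennable d'un groupe localement compact sur une alg\`ebre de von Neumann}, Math. Scand. 45 (1979), 289--304.
\bibitem{Ar} C. Arf, \textit{Untersuchungen \"uber quadratische Formen in K\"orpern der Charakteristik 2, I}, J. Reine Angew. Math. 183 (1941), 148--167.
\bibitem{AtSc} M. Atiyah and W. Schmid, \textit{A geometric construction of the discrete series for semisimple Lie groups}, Invent. Math. 42 (1977), 1--62.
\bibitem{BaRa} J. Bassi and F. R{\u a}dulescu, \textit{A mixing property for the action of $\SL(3,\zz)\times\SL(3,\zz)$ on the Stone-{\v C}ech boundary of $\SL(3,\zz)$}, arXiv preprint (2021).
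\bibitem{BGO} M. Blufstein, K. Goldman and K. Oyakawa, \textit{Strong solidity classification of Coxeter groups}, arXiv:2511.20559.
\bibitem{ChIo} I. Chifan and A. Ioana, \textit{Ergodic subequivalence relations induced by a Bernoulli action}, Geom. Funct. Anal. 20 (2010), 53--67.
\bibitem{Fo} G. B. Folland, \textit{Harmonic analysis in phase space}, Princeton University Press, 1989.
\bibitem{Fu} A. Furman, \textit{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. 150 (1999), 1059--1081.
\bibitem{Jo} P. Jolissaint, \textit{Solid factors associated to the linear action of $\SL_2(\zz)$ on $\zz^n$}, arXiv:2611.10742.
\bibitem{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, \textit{The book of involutions}, American Mathematical Society, 1998.
\bibitem{Ma} G. A. Margulis, \textit{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem{OA} OpenAI, \textit{Arithmeticity of twisted finite correspondences for lattices over local fields}, preprint (2026), github.com/openai/math.
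\bibitem{Oz1} N. Ozawa, \textit{Solid von Neumann algebras}, Acta Math. 192 (2004), 111--117.
\bibitem{Oz2} N. Ozawa, \textit{An example of a solid von Neumann algebra}, Hokkaido Math. J. 38 (2009), 557--561.
\bibitem{Po} S. Popa, \textit{Strong rigidity of ${\rm II}_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. 165 (2006), 369--408.
\bibitem{PoVa} S. Popa and S. Vaes, \textit{Cocycle and orbit superrigidity for lattices in $\SL(n,\rr)$ acting on homogeneous spaces}, in: Geometry, rigidity, and group actions, University of Chicago Press, 2011, 419--451.
\bibitem{Se} J.-P. Serre, \textit{Trees}, Springer, 1980.
\bibitem{Sk} G. Skandalis, \textit{Une notion de nucl\'earit\'e en $K$-th\'eorie (d'apr\`es J. Cuntz)}, $K$-Theory 1 (1988), 549--573.
\bibitem{Ti} J. Tits, \textit{Reductive groups over local fields}, Proc. Sympos. Pure Math. 33, Part 1 (1979), 29--69.
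\bibitem{We} A. Weil, \textit{Basic number theory}, Springer, 1967.
\bibitem{Zi} R. J. Zimmer, \textit{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.
\end{thebibliography}

\end{document}
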